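\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\hsp}{\mathfrak{h}^{\mathrm{sp}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\disc}{disc}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rmk}{Remark}[section]
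\numberwithin{equation}{section}

\title[Analytic newvectors for $\SO(2n+1)$]{Analytic newvectors for odd orthogonal groups via coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an archimedean analogue of the existence, minimality and multiplicity assertions in Gross's newform conjecture for the split group $\SO(2n+1)$, for every $n$, over $\R$ and over $\C$. Every generic irreducible unitary representation $\pi$ contains a vector that is almost invariant under an archimedean paramodular set whose level is the analytic conductor $C(\pi)$. No such vector exists at a substantially smaller level. At level $X\ge C(\pi)$ the number of such vectors has exact order $(1+\log(X/C(\pi)))^n$.

The estimates are uniform in $\pi$. They need no bound towards temperedness, and they allow the conductor to drop.
\end{abstract}

\maketitle

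\tableofcontents

\part{Introduction}

\section{Motivation}

The conductor of a representation is defined through its $L$- and $\epsilon$-factors. A trace formula, however, sees only test functions. To average over a family ordered by conductor one therefore wants to read off the conductor from the invariance properties of vectors. This is what a theory of \emph{newvectors} does.

\subsection{Conductors and fixed vectors}

For $\GL(n)$ over a $p$-adic field the theory is due to Casselman \cite{Cas} and Jacquet--Piatetski-Shapiro--Shalika \cite{JPSS}. For the split group $\SO(2n+1)$, Gross \cite{Gr} introduced a sequence of \emph{paramodular} subgroups $K(\mathfrak{p}^m)$, all containing a fixed hyperspecial subgroup of $\SO(2n)$. He conjectured that a generic representation first acquires a $K(\mathfrak{p}^m)$-fixed vector when $m$ equals its conductor exponent $a$, and that the fixed space is then a line. For $m>a$ the predicted dimension has order $(m-a)^n$. We refer to Roberts--Schmidt \cite{RS} for $n=2$, and to Tsai \cite{Ts} and Cheng \cite{Ch} for work in higher rank.

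\subsection{The archimedean problem}

Over $\R$ and $\C$ these groups have no compact open subgroups, and the relevant invariant is the analytic conductor of Iwaniec--Sarnak \cite{IS}. Jana and Nelson \cite{JN} showed that for $\GL_n(\R)$ this conductor is detected by vectors that are \emph{almost} invariant under thin neighbourhoods of the identity. Their \emph{analytic newvectors} let one treat an archimedean conductor family much like a level family; see \cite{Ja}.

This raises the question of whether Gross's conjecture has an archimedean counterpart. The case $n=1$ over $\R$ is contained in \cite{JN}, as $\SO(3)=\mathrm{PGL}(2)$. We know of no earlier result for any $n\ge2$. In this paper we answer the question for all $n$.

\subsection{Absence of a Kirillov model}

On $\GL(n)$ one can write the newvector down, namely as a fixed bump function in the Kirillov model. For $n\ge2$ no comparable model is available on $\SO(2n+1)$. One might turn to the microlocal calculus of Nelson--Venkatesh \cite{NV}. But the conductor is a \emph{product} of parameters that may have unrelated sizes, and the vectors we seek span a space of bounded dimension. So there is no large volume against which error terms could be neglected.

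We do not construct the vector. We count almost invariant vectors by an exact character formula, and show that the count is positive.

\section{Main results}\label{sec:main}

Let $F$ be $\R$ or $\C$, let $d:=[F:\R]$, and let $n\ge1$. Let $W$ be the split quadratic space of dimension $2n$ over $F$, and $V:=W\oplus Fe$ with $(e,e)=1$. Put $G:=\SO(V)$ and $H:=\SO(W)$. We write the elements of the Lie algebra $\g$ of $G$ as
\[
(A,w):=\begin{pmatrix}A&w\\-w^*&0\end{pmatrix},\qquad A\in\h,\quad w\in W,
\]
where $w^*$ is the linear form $u\mapsto(w,u)$. For $X\ge1$ and $\tau>0$ we define the \emph{archimedean paramodular set}
\[
K(X,\tau):=\left\{\exp(A,w)\ :\ |A|^2+X^{1/d}|w|^2<\tau^2\right\}.
\]
For small fixed $\tau$ it has volume $\asymp X^{-n}$ and contains a fixed neighbourhood of the identity in $H$, just like its $p$-adic model.

The infinitesimal character of an irreducible representation $\pi$ of $G$ consists of a tuple $(\lambda^\iota_1,\dots,\lambda^\iota_n)\in\C^n$ for each embedding $\iota:F\to\C$ over $\R$. We set
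\[
C(\pi):=\prod_\iota\prod_{j=1}^n(1+|\lambda_j^\iota|)^2,\qquad L=L(\pi,X):=1+\log^+\frac{X}{C(\pi)}.
\]
Up to bounded factors, $C(\pi)$ is the analytic conductor of the standard $L$-function of $\pi$, which has degree $2n$. Other notation is collected in \S\ref{sec:notation}.

\begin{thm}\label{thm:existence}
Let $\pi$ be a generic irreducible unitary representation of $G$, and let $X\ge C(\pi)$. There is a non-zero space $\cE$ of smooth vectors in $\pi$ with the following properties:
\begin{itemize}
\item $\dim\cE\gg L^n$;
\item $\|\pi(g)v-v\|\ll\tau\|v\|$ for all $v\in\cE$, $\tau>0$ and $g\in K(X,\tau)$;
\item if $Z_1,\dots,Z_k$ are unit vectors in $\g$, of which $b$ lie in $W$ and the rest in $\h$, then $\|\pi(Z_1)\cdots\pi(Z_k)v\|\ll_k X^{b/(2d)}\|v\|$ for all $v\in\cE$.
\end{itemize}
The implied constants do not depend on $\pi$ or $X$.
\end{thm}

Both the level and the dimension are optimal. Let $\cN(\pi;X,\tau,\delta)$ be the supremum of the dimensions of the subspaces of $\pi$ on which $\|\pi(g)v-v\|\le\delta\|v\|$ for all $g\in K(X,\tau)$.

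\begin{thm}\label{thm:upper}
Fix $\tau>0$ and $0<\delta<1$. Let $\pi$ be an irreducible unitary representation of $G$, and let $X\ge1$.
\begin{enumerate}
\item If $\cN(\pi;X,\tau,\delta)\ne0$ then $C(\pi)\ll_{\tau,\delta}X$.
\item If $\pi$ is generic or tempered then $\cN(\pi;X,\tau,\delta)\ll_{\tau,\delta}L^n$.
\end{enumerate}
\end{thm}

\begin{rmk}
Let $\tau$ be small in terms of $\delta$, and let $\pi$ be generic. Then almost invariant vectors first appear at a level $\asymp C(\pi)$, and there they span a space of bounded dimension. From level $C(\pi)$ on, $\cN\asymp L^n$. As in \cite{JN}, bounded multiplicity takes the place of multiplicity one.
\end{rmk}

For tempered representations a smooth version of the count has an asymptotic formula. In \S\ref{sec:test} we attach to a smooth function $\phi$ supported in the unit ball of $\g$ an operator $\pi_{X,\tau}(\phi)$, which averages $\pi$ over $K(X,\tau)$ with weight $\phi$. Let $\hsp$ be the set of $A\in\h$ having $2n$ distinct eigenvalues $\pm a_1,\dots,\pm a_n$, all in $F$. Put $\Delta(A):=\prod_{i<j}(a_i^2-a_j^2)$.

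\begin{thm}\label{thm:trace}
Fix $\phi$ and a sufficiently small $\tau>0$. Let $\pi$ be an irreducible unitary representation of $G$, let $X\ge1$, and let $N\ge0$.
\begin{enumerate}
\item If $\pi$ is generic or tempered then
\[
\tr\pi_{X,\tau}(\phi)\ll_N L^n\min\left(1,X/C(\pi)\right)^N.
\]
\item If $\pi$ is generic and tempered then
\[
\tr\pi_{X,\tau}(\phi)=\kappa\left(\log^+\frac X{C(\pi)}\right)^n\int_{\hsp}\frac{\hat\phi(\tau A,0)}{|\Delta(A)|^d}\dd A+O(L^{n-1}),
\]
where $\kappa>0$ depends only on $n$ and $F$.
\item If $\pi$ is tempered and not generic then
\[
\tr\pi_{X,\tau}(\phi)\ll_N L^{n-1}\Big(1+\min_{\iota,j}|\lambda^\iota_j|\Big)^{-N}.
\]
\end{enumerate}
The implied constants may depend on $\phi$ and $\tau$, but not on $\pi$ or $X$.
\end{thm}

We record one global consequence, to show how the vectors enter a trace formula.

\begin{cor}\label{cor:weyl}
Let $\Gamma$ be a torsion-free cocompact lattice in $G$, and let $m_\Gamma(\pi)$ be the multiplicity of $\pi$ in $L^2(\Gamma\backslash G)$. Then
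\[
\sum_{\substack{\pi\ \mathrm{generic}\\ C(\pi)\le X}}m_\Gamma(\pi)\left(1+\log\frac X{C(\pi)}\right)^n\ll_\Gamma X^n.
\]
\end{cor}

\subsection{Comparison with other work}

The closest earlier work is \cite{JN}, to which the notion of an analytic newvector is due.
\begin{enumerate}
\item The existence theorem in \cite{JN} concerns $\vartheta$-tempered representations of $\GL_n(\R)$ with $\vartheta<1/2$. Its proof uses the Rankin--Selberg functional equation. We use no zeta integral, and we cover the whole generic unitary dual, including at complex places.
\item The trace estimate in \cite{JN} decays like a fixed power of $X/C(\pi)$, and rapid decay is stated there as an expectation. Theorem \ref{thm:trace}(1) gives rapid decay for our groups.
\item In one respect we prove less. Jana and Nelson also bound the Whittaker functional from below on their vector. We do not obtain such a bound. Our results can thus be fed into the Selberg trace formula, but not yet into the Kuznetsov formula.
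\item Counting microlocalized vectors by Kirillov's formula, and fibring a coadjoint orbit of $G$ over $\h$, are ideas from \cite{NV}. The degeneration of $G$ that we use is a classical contraction; see \cite{DR}. What is new is the volume estimate in Proposition \ref{prop:volume}, which is uniform over all orbits, and its use at bounded volume.
\end{enumerate}
There is also an algebraic archimedean newform theory for $\GL(n)$, due to Humphries \cite{Hu}. It is based on $K$-types and measures a different invariant.

\subsection{High-level sketch}

Take $F=\R$ and $\pi$ tempered. By Kirillov's formula, the trace of an average over $K(X,\tau)$ is roughly the symplectic volume of
\[
\left\{(A,w)\in\cO_\pi\ :\ |A|\ll1,\ |w|\ll X^{1/2}\right\},
\]
where $\cO_\pi$ is a union of orbits with a given characteristic polynomial. The largest coefficient of this polynomial has size $C(\pi)$. Every coefficient is at most \emph{quadratic} in $w$. This explains why the threshold is $X\asymp C(\pi)$, whatever the individual sizes of the $\lambda_j$.

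For fixed $A$, the possible $w$ form one orbit of the centralizer of $A$. This centralizer is a torus, and each of its non-compact factors contributes a length of about $\log(X/C(\pi))$. So split $A$ contribute $L^n$, and all other $A$ contribute less. We show that the points with split $A$ lie in a single orbit, and that this orbit occurs in $\cO_\pi$ exactly when $\pi$ is generic.

A large trace does not by itself produce a vector. We therefore take an averaging operator $S$, and bound $\tr S^3$ from below and $\tr S^*S$ from above. This forces $\gg L^n$ singular values of $S$ to be $\gg1$. The corresponding singular vectors span $\cE$. If $\pi$ is not tempered, the orbit acquires a bounded imaginary part, which we absorb by making $\tau$ small.

\section{Basic notations}\label{sec:notation}

We fix a basis $x_{\pm1},\dots,x_{\pm n}$ of $W$ with $(x_i,x_{-i})=1$ and all other products zero. We give $W$ and $W\otimes_F\C$ the norm for which this basis is orthonormal. We give $\h$ the Hilbert--Schmidt norm and put $|(A,w)|^2:=|A|^2+|w|^2$. On $\C$ the symbol $|\cdot|$ is the usual modulus.

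We regard $G$ as a real group. We identify $\g$ with its real dual through
\[
\langle\xi,Y\rangle:=\tfrac12\tr_{F/\R}\tr(\xi Y),
\]
for which $\h$ and $W$ are orthogonal. We set $\hat\phi(\xi):=\int_\g\phi(Y)e^{i\langle\xi,Y\rangle}\dd Y$. The Jacobian of $\exp:\g\to G$, normalized by $j(0)=1$, is denoted by $j$. It is an even function.

Given $X\ge1$ we always put
\[
T:=X^{1/(2d)},\qquad D_T(A,w):=(A,w/T).
\]
The map $D_T$ is symmetric for $\langle\,,\rangle$ and does not increase norms. We have $K(X,\tau)=\{\exp(\tau D_TY):|Y|<1\}$.

For a polynomial $P$ we write $\|P\|$ for the largest modulus of a coefficient. If $P$ is monic of degree $n$, then
\begin{equation}\label{eq:mahler}
\|P\|\asymp\prod_{P(\zeta)=0}(1+|\zeta|),
\end{equation}
with roots counted with multiplicity. Implied constants may always depend on $n$.

\section{Preliminaries and set-up}

\subsection{Characteristic polynomials}

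For $\xi=(A,w)$ we define monic polynomials $P_\xi,Q_A\in F[z]$ of degree $n$ by
\[
\det(t-\xi)=tP_\xi(t^2),\qquad\det(t-A)=Q_A(t^2).
\]
We expand the first determinant in blocks. As $(w,A^kw)=0$ for odd $k$, we get
\begin{equation}\label{eq:charpoly}
P_\xi(z)=Q_A(z)\Big(1+\big(w,(z-A^2)^{-1}w\big)\Big).
\end{equation}
In particular, the non-leading coefficients $p_1,\dots,p_n$ of $P_\xi$ have degree at most $2$ in $w$. By Cramer's rule,
\begin{equation}\label{eq:cramer}
\big(e,(t-\xi)^{-1}e\big)=\frac{Q_A(t^2)}{tP_\xi(t^2)}.
\end{equation}

\subsection{Regular orbits and their measures}\label{sec:orbits}

An element of $\g$ is \emph{regular} if its centralizer has dimension $n$ over $F$. For monic $P\in F[z]$ of degree $n$, let $\cO_P$ be the set of regular $\xi\in\g$ with $P_\xi=P$. It is a finite union of $G$-orbits. Let $\omega_P$ be the sum of their normalized symplectic measures.

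We use the following results of Kostant \cite{Ko1} over $\C$. The differentials of $p_1,\dots,p_n$ are independent exactly at the regular elements. The other elements form a set of codimension at least two. Each fibre of $\xi\mapsto P_\xi$ is irreducible.

Consider the wedge product of the symplectic volume form along the orbits with $\mathrm{d}p_1\wedge\dots\wedge\mathrm{d}p_n$. It is an algebraic top form without zeros or poles on the regular set. Hence it is a constant multiple of $\mathrm{d}\xi$. Thus, up to a constant independent of $P$,
\begin{equation}\label{eq:leray}
\omega_P\ \text{ is the measure attached to the form }\ \frac{\mathrm{d}\xi}{\mathrm{d}p_1\wedge\dots\wedge\mathrm{d}p_n}.
\end{equation}

\subsection{Tempered characters}\label{sec:kirillov}

Let $\Omega$ be the set of $Y\in\g$ whose eigenvalues on $V$ have modulus less than $1$. If $\pi$ has character $\Theta_\pi$, we put $\theta_\pi:=j^{1/2}\cdot(\Theta_\pi\circ\exp)$ on $\Omega$. Thus
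\[
\theta_\pi(\psi)=\tr\int_\g\psi(Y)j(Y)^{1/2}\pi(\exp Y)\dd Y,\qquad\psi\in C_c^\infty(\Omega).
\]

Let $\pi$ be irreducible and tempered. Kirillov's formula, proved by Rossmann \cite{Ro1,Ro2} (see also \cite[\S6]{NV}), states that
\begin{equation}\label{eq:kirillov}
\theta_\pi(\psi)=\int_{\cO_\pi}\hat\psi\dd\omega_P
\end{equation}
for a non-empty union $\cO_\pi\subset\cO_P$ of orbits. Here $P$ is the polynomial for which $\iota(P)$ has the roots $-(\lambda_j^\iota)^2$. By \eqref{eq:mahler} we have $\|P\|^d\asymp C(\pi)$.

The formula is often stated only near $0$, but it then holds on all of $\Omega$. Indeed, both sides are invariant eigendistributions. By \cite{HC2} they are locally integrable functions, analytic on the regular semisimple set. Every connected component of that set in $\Omega$ accumulates at $0$. The same statements hold for the Levi subgroups of $G$.

\subsection{Generic representations}\label{sec:generic}

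The group $G$ is adjoint, so genericity does not depend on the choice of a non-degenerate character. Put $r_0:=dn^2$, which is half the real dimension of a regular orbit. Let $\pi$ be irreducible, of Gelfand--Kirillov dimension $r\le r_0$. We need three facts.
\begin{itemize}
\item[(G1)] The representation $\pi$ is generic if and only if $r=r_0$. In that case it equals its standard module. That is, $\pi\cong\Ind_{MU}^G(\sigma\otimes e^\nu)$, where $MU$ is a parabolic subgroup, $\sigma$ is an irreducible tempered representation of $M$, and $e^\nu$ is a positive character of $M$. See \cite{Ko2} and \cite[Theorem 6.2]{Vo}.
\item[(G2)] If $\pi$ is unitary, then its Langlands exponent $\nu$ is bounded in terms of $G$ alone \cite[Ch.~IV, \S5]{BW}.
\item[(G3)] As $s\to0^+$, the distribution $s^r\theta_\pi(sY)$ tends to the Fourier transform of a non-zero linear combination of invariant measures on nilpotent orbits of real dimension $2r$ \cite{BV}.
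\end{itemize}

\subsection{An integrability estimate}

Let $\disc(A)$ be the discriminant of $\det(t-A)$, and let $z_i=a_i^2$ be the roots of $Q_A$. For monic $P$ of degree $n$ we define
\begin{gather*}
\cD_P(A):=\disc(A)\prod_{i=1}^n\frac{P(z_i)}{\|P\|},\\
\ell(A):=1+\log(1+|A|)+\log^+\frac1{|\cD_P(A)|}.
\end{gather*}
The function $|\Delta(A)|=\prod_{i<j}|z_i-z_j|$ makes sense on all of $\h$.

\begin{lem}\label{lem:integrable}
For $k\ge0$ and $R\ge1$ we have, uniformly in $P$,
\[
\int_{|A|\le R}\frac{\ell(A)^k}{|\Delta(A)|^d}\dd A\ll_k R^{\dim_\R\h}(1+\log R)^k.
\]
\end{lem}

\begin{proof}
The function $|\Delta|^{2d}$ is the modulus of the Weyl discriminant of the real Lie algebra $\h$. By Harish-Chandra \cite{HC1}, the orbital integrals of a test function are bounded after multiplication by $|\Delta|^d$. Weyl's integration formula then shows that $|\Delta|^{-d}$ is locally in $L^{1+\eta}$ for some $\eta>0$. It is also homogeneous of degree $\le0$.

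The polynomial $P/\|P\|$ lies in the unit sphere of the polynomials of degree $\le n$. So $\cD_P$ lies in a fixed compact set of non-zero polynomials on $\h$. By the sublevel set estimate for polynomials \cite{CW}, the set $\{|A|\le R:|\cD_P(A)|<\epsilon\}$ has volume $\ll R^{\dim_\R\h}\epsilon^c$, for some $c>0$ depending only on $n$. Hence, for every $q<\infty$, the mean of $\ell^q$ over the ball $|A|\le R$ is $\ll_q(1+\log R)^q$. We conclude by H\"older's inequality.
\end{proof}

\section{Choice of test functions}\label{sec:test}

Let $C^\infty_r$ be the space of smooth functions on $\g$ supported in $|Y|\le r$. For a unitary representation $\pi$, a function $\phi\in C^\infty_4$ and small $\tau>0$, we define
\[
\pi_{X,\tau}(\phi):=\int_\g\phi(Y)\,j(\tau D_TY)^{1/2}\,\pi\big(\exp(\tau D_TY)\big)\dd Y.
\]
The next lemma says that these operators obey a calculus that is uniform in $X$.

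\begin{lem}\label{lem:calculus}
There is $\tau_0>0$ such that the following holds for all $0<\tau\le\tau_0$ and $X\ge1$.
\begin{enumerate}
\item We have $\|\pi_{X,\tau}(\phi)\|\le2\|\phi\|_{L^1}$. The adjoint of $\pi_{X,\tau}(\phi)$ is $\pi_{X,\tau}(\phi^*)$, where $\phi^*(Y):=\overline{\phi(-Y)}$.
\item Fix $\phi_1,\dots,\phi_k\in C^\infty_1$ with $k\le3$. Then
\[
\pi_{X,\tau}(\phi_1)\cdots\pi_{X,\tau}(\phi_k)=\pi_{X,\tau}(\phi_1*\dots*\phi_k+\tau\psi).
\]
Here $*$ is additive convolution, and $\psi$ lies in a bounded subset of $C^\infty_4$ independent of $\pi$, $X$ and $\tau$.
\item Let $Z\in\g$ with $|Z|\le1$, and let $\phi\in C^\infty_4$. Then
\[
\pi(\tau D_TZ)\,\pi_{X,\tau}(\phi)=\pi_{X,\tau}(\nabla\phi).
\]
Here $\nabla$ is a first-order differential operator. On $|Y|\le4$, each derivative of its coefficients is bounded independently of $Z$, $X$ and $\tau$.
\end{enumerate}
\end{lem}

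\begin{proof}
We transport the Lie bracket by the map $\tau D_T$. Since $[W,W]\subset\h$, the new bracket of $(A,w)$ and $(A',w')$ is
\[
\tau\Big([A,A']+T^{-2}[(0,w),(0,w')],\ Aw'-A'w\Big).
\]
This is a polynomial in $(\tau,T^{-1})$, so it extends to the compact set $[0,\tau_0]\times[0,1]$.

For small $\tau_0$ the Campbell--Hausdorff series of this bracket converges on $|Y|\le10$. It gives a local group law that is analytic in all variables, including $\tau$ and $T^{-1}$, and that reduces to addition at $\tau=0$. Likewise $j(\tau D_TY)$ is the determinant of a power series in the adjoint action for the new bracket. So it is analytic in $(Y,\tau,T^{-1})$ and equals $1$ at $\tau=0$. After shrinking $\tau_0$ it lies between $1/2$ and $2$. This gives (1).

The product in (2) is the integral of $\pi$ against the push-forward of a product measure under the group law. Multiplication is a diffeomorphism onto its image in the last variable. So the push-forward has a density that is smooth in $(Y,\tau,T^{-1})$ and supported in $|Y|\le4$. At $\tau=0$ this density is $\phi_1*\dots*\phi_k$. Taylor's formula in $\tau$ gives (2).

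In these coordinates, left translation by $\exp(s\tau D_TZ)$ is generated by a vector field with uniformly smooth coefficients. Integration by parts gives (3).
\end{proof}

We also take $\tau_0$ so small that the ball $|Y|\le4\tau_0$ lies in $\Omega$.

\part{Coadjoint orbits}

This part contains no representation theory. Throughout, $P\in F[z]$ is monic of degree $n$, and $T\ge1$. We put
\[
\cL:=1+\log^+\frac{T^2}{\|P\|},\qquad\cB(R):=\{\xi\in\g:|D_T\xi|\le R\}.
\]
All estimates are uniform in $P$ and $T$.

\section{The distinguished orbit}

Let $\cS$ be the set of $\xi\in\g$ for which there is $u\in V$ with
\[
(u,\xi^ku)=0\quad(0\le k<2n),\qquad(u,\xi^{2n}u)\ne0.
\]
It is a $G$-invariant cone. It is the union of the orbits through Kostant's section, which are called \emph{distinguished} in \cite{BG}. We prove directly the few properties that we need.

\begin{lem}\label{lem:one-orbit}
Two elements of $\cS$ with the same characteristic polynomial are conjugate under $G$.
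\end{lem}

\begin{proof}
Let $\xi$ and $u$ be as above, and put $c:=(u,\xi^{2n}u)$. We have $(\xi^iu,\xi^ku)=(-1)^i(u,\xi^{i+k}u)$. So the Gram matrix of $u,\xi u,\dots,\xi^{2n}u$ is anti-triangular. Its determinant is $\pm c^{2n+1}$, with a sign depending only on $n$. Hence these vectors form a basis, and the discriminant of $V$ determines $c$ modulo squares.

Given a second pair $\xi',u'$ with $P_{\xi'}=P_\xi$, we may therefore rescale $u'$ so that $c'=c$. By Cayley--Hamilton, $(u,\xi^ku)=(u',\xi'^ku')$ for all $k$. So $\xi^iu\mapsto\xi'^iu'$ is an isometry that conjugates $\xi$ to $\xi'$. Either this isometry or its negative lies in $G$.
\end{proof}

\begin{lem}\label{lem:criterion}
Let $\xi\in\g$, let $\chi(t):=tP_\xi(t^2)$, and let $u_0\in V$. Define a polynomial $q$ by
\[
\big(u_0,(t-\xi)^{-1}u_0\big)=\frac{q(t^2)}{\chi(t)}.
\]
Suppose that $q(t^2)$ is non-zero at every root of $\chi$. If $F=\R$, suppose also that it has the same sign at all roots of $\chi$ on the imaginary axis. Then $\xi\in\cS$.
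\end{lem}

\begin{proof}
Put $\beta(t):=\varepsilon/q(t^2)$ with $\varepsilon=\pm1$. For $F=\R$ we choose $\varepsilon$ so that $\beta$ is positive at the roots of $\chi$ on the imaginary axis.

We define a holomorphic function $f$ near the roots of $\chi$. Near roots with positive real part we take $f=\beta$. Near roots with negative real part we take $f=1$. Near roots on the imaginary axis we take an even square root of $\beta$, namely the principal one if $F=\R$. Then $f(t)f(-t)=\beta(t)$, and for $F=\R$ also $f(\bar t)=\overline{f(t)}$. By Hermite interpolation we may replace $f$ by a polynomial over $F$ with
\[
f(t)f(-t)q(t^2)\equiv\varepsilon\pmod{\chi(t)}.
\]
Put $u:=f(\xi)u_0$. The adjoint of $f(\xi)$ is $f(-\xi)$. Integrating over a large circle, we get
\[
(u,\xi^ku)=\frac1{2\pi i}\oint\frac{t^kf(t)f(-t)q(t^2)}{\chi(t)}\dd t=\frac\varepsilon{2\pi i}\oint\frac{t^k}{\chi(t)}\dd t.
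\]
This is $0$ for $k<2n$ and $\varepsilon$ for $k=2n$.
\end{proof}

\begin{prop}\label{prop:distinguished}
\begin{enumerate}
\item The set $\cS$ contains a neighbourhood of every regular nilpotent element.
\item Let $\xi=(A,w)\in\cO_P$ with $\cD_P(A)\ne0$, and suppose $\xi\notin\cS$. Then $A\notin\hsp$, and $|A|^2\ge|\zeta|$ for some root $\zeta$ of $P$.
\end{enumerate}
\end{prop}

\begin{proof}
A regular nilpotent $\xi_0$ has a cyclic vector $u_0$. The non-zero vector $\xi_0^{2n}u_0$ is orthogonal to $\xi_0^ku_0$ for all $k\ge1$. Hence $q(0)=(u_0,\xi_0^{2n}u_0)\ne0$. For $\xi$ near $\xi_0$ all roots of $\chi$ are near $0$, and $q$ varies continuously. So Lemma \ref{lem:criterion} gives (1).

For (2) we take $u_0=e$, so that $q=Q_A$ by \eqref{eq:cramer}. The condition $\cD_P(A)\ne0$ implies that $Q_A$ is non-zero at $0$ and at the roots of $P$. As $\xi\notin\cS$, we must have $F=\R$, and the sign condition of Lemma \ref{lem:criterion} must fail.

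The Gram matrix of $W$ has determinant $(-1)^n$, and its product with $A$ is skew-symmetric. Thus $(-1)^nQ_A(0)=(-1)^n\det A$ is the square of a Pfaffian, and is positive. So $(-1)^nQ_A(\zeta)<0$ at some negative root $\zeta$ of $P$. But $(-1)^nQ_A(z)>0$ as $z\to-\infty$. Hence $Q_A$ has a real root below $\zeta$. This means that $A$ has a purely imaginary eigenvalue of modulus greater than $|\zeta|^{1/2}$.
\end{proof}

\section{Volume estimates}

\subsection{The fibres over $\h$}

Fix $A$ with $\cD_P(A)\ne0$. Choose eigenvectors $v_{\pm i}\in W\otimes_F\C$ with eigenvalues $\pm a_i$ and with $(v_i,v_{-i})=1$. Write $w=\sum_{i=1}^n(u_iv_i+u_{-i}v_{-i})$. Then \eqref{eq:charpoly} becomes
\[
P_{(A,w)}(z)=Q_A(z)+\sum_{i=1}^n2u_iu_{-i}\prod_{k\ne i}(z-z_k).
\]
So $P_{(A,w)}=P$ if and only if
\begin{equation}\label{eq:fibre}
2u_iu_{-i}=\frac{P(z_i)}{Q_A'(z_i)}\qquad(1\le i\le n).
\end{equation}
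The right-hand sides are non-zero. Hence the complex solutions form a torsor under the centralizer $Z_A$ of $A$ in $H$, which is a torus. At each solution the map $w\mapsto P_{(A,w)}$ is a submersion, so $(A,w)$ is regular.

In particular, $\cD_P(A)$ does not vanish identically on the irreducible complex fibre over $P$. Thus $\cD_P(A)\ne0$ for $\omega_P$-almost every $(A,w)$.

The basis $v_{\pm i}$ has the same Gram matrix as $x_{\pm i}$, so $\mathrm{d}w=\pm\bigwedge_i\mathrm{d}u_i\wedge\mathrm{d}u_{-i}$. The coefficient matrix of the polynomials $\prod_{k\ne i}(z-z_k)$ has determinant $\pm\Delta(A)$. Therefore \eqref{eq:leray} gives
\begin{equation}\label{eq:disintegration}
\int_{\cO_P}\Psi\dd\omega_P=c_0\int_\h\left(\int\Psi(A,w)\dd\nu_A(w)\right)\frac{\mathrm{d}A}{|\Delta(A)|^d}.
\end{equation}
Here $c_0>0$ depends only on $n$ and $F$, and $\nu_A$ is the measure attached to $\bigwedge_{i=1}^n\mathrm{d}u_i/u_i$ on the set of solutions $w\in W$ of \eqref{eq:fibre}.

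This set is either empty or a torsor under $Z_A(F)$. If $F=\C$ then $Z_A(F)=(\C^\times)^n$. If $F=\R$ then $Z_A(F)$ has a factor $\R^\times$ for each pair of real eigenvalues, a circle for each pair of imaginary eigenvalues, and a factor $\C^\times$ for each remaining quadruple. Let $s(A)$ be the number of non-compact factors. Then $s(A)=n$ for $A\in\hsp$, and in that case solutions exist. Otherwise $s(A)\le n-1$.

We measure the size of $w$ by
\[
m(w):=\max_{1\le|i|\le n}|u_iv_i|.
\]

\begin{lem}\label{lem:fibre}
Write $\ell=\ell(A)$, and let $k\in\R$.
\begin{enumerate}
\item We have $|w|\ll m(w)\le e^{O(\ell)}|w|$.
\item We have $\nu_A\{m(w)\le e^kT\}\ll(\cL+|k|+\ell)^{s(A)}$.
\item If $A\in\hsp$ then
\[
\nu_A\{m(w)\le e^kT\}=c_1\prod_{i=1}^n\max\left(0,\ \log\frac{T^2}{\|P\|}+2k+\epsilon_i\right).
\]
Here $c_1>0$ depends only on $n$ and $F$, and the numbers $\epsilon_i=O(\ell)$ do not depend on $k$.
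\end{enumerate}
\end{lem}

\begin{proof}
The differences of eigenvalues of $A$ and the numbers $P(z_i)/\|P\|$ are all $\ll(1+|A|)^{2n}$. Up to sign, $\cD_P(A)$ is a product of these quantities in which each of them occurs. So each has modulus $e^{O(\ell)}$. The same then holds for $Q_A'(z_i)$.

The spectral projector onto $v_i$ has norm $|v_i||v_{-i}|\ge1$. By Lagrange's interpolation formula this norm is $e^{O(\ell)}$. This proves (1).

By \eqref{eq:fibre}, the product $|u_iv_i|\,|u_{-i}v_{-i}|$ is constant on the fibre. We write it as $\|P\|e^{-\epsilon_i}$, so that $\epsilon_i=O(\ell)$. Put $y_i:=\log|u_iv_i|$. The condition $m(w)\le e^kT$ says that
\[
\log\|P\|-\epsilon_i-k-\log T\le y_i\le k+\log T\qquad(1\le i\le n).
\]
For each non-compact factor of $Z_A(F)$ choose one index $i$ belonging to it. The corresponding $y_i$ define a map from the fibre to $\R^{s(A)}$. If the fibre is not empty, this map pushes $\nu_A$ forward to a multiple of Lebesgue measure, and the multiple depends only on the type of the torus. This gives (2) and (3).
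\end{proof}

\subsection{Upper and lower bounds}

Put $B:=\dim_\R\h+1$.

\begin{prop}\label{prop:volume}
\begin{enumerate}
\item For $R\ge1$ we have $\omega_P(\cB(R))\ll R^B\cL^n$. The part of $\cB(R)$ where $A\notin\hsp$ has measure $\ll R^B\cL^{n-1}$.
\item For every $c>0$ there is $R_0\ge1$ such that $\omega_P(\cB(R_0)\cap\cS)\gg\cL^n$ whenever $T^2\ge c\|P\|$.
\end{enumerate}
\end{prop}

\begin{proof}
On $\cB(R)$ we have $|A|\le R$ and $m(w)\le e^{O(\ell(A))}RT$. By Lemma \ref{lem:fibre}(2), the fibre over $A$ contributes
\[
\ll\cL^{s(A)}\big(\ell(A)+\log R\big)^n.
\]
So (1) follows from \eqref{eq:disintegration} and Lemma \ref{lem:integrable}.

For (2), fix a compact subset of $\hsp$ of positive measure. On it $|\Delta|\asymp1$. By Lemma \ref{lem:integrable} and Markov's inequality, $\ell(A)\ll1$ on at least half of this set. For such $A$ and a sufficiently large constant $k=k(c)$, every factor in Lemma \ref{lem:fibre}(3) is at least $\cL$. The points counted there satisfy $|w|\ll e^kT$, so they lie in $\cB(R_0)$ for a suitable $R_0$. They lie in $\cS$ by Proposition \ref{prop:distinguished}(2). We conclude by \eqref{eq:disintegration}.
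\end{proof}

\subsection{The main term}

\begin{prop}\label{prop:main-term}
Fix a Schwartz function $\Psi$ on $\g$. Then
\[
\int_{\cO_P\cap\cS}\Psi(D_T\xi)\dd\omega_P=c_0c_1(\cL-1)^n\int_{\hsp}\frac{\Psi(A,0)}{|\Delta(A)|^d}\dd A+O(\cL^{n-1}).
\]
Moreover, if $\rho$ is the smallest modulus of a root of $P$, then
\[
\int_{\cO_P\smallsetminus\cS}|\Psi(D_T\xi)|\dd\omega_P\ll_N\cL^{n-1}(1+\rho)^{-N}.
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop:distinguished}(2), almost every point of $\cO_P\smallsetminus\cS$ has $A\notin\hsp$ and $|A|\ge\rho^{1/2}$. The second claim follows by summing Proposition \ref{prop:volume}(1) over dyadic $R$. In the same way, the points with $A\notin\hsp$ contribute $O(\cL^{n-1})$ to the first integral.

Now let $A\in\hsp$ with $\cD_P(A)\neq0$. The whole fibre over $A$ lies in $\cS$. By Lemma \ref{lem:fibre}(3),
\[
\nu_A\{m(w)\le T\}=c_1(\cL-1)^n+O(\cL^{n-1}\ell^n).
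\]
The same formula shows that, for $k\in\Z$, the shell $e^kT<m(w)\le e^{k+1}T$ has measure $\ll(\cL+|k|+\ell)^{n-1}$. On this shell Lemma \ref{lem:fibre}(1) gives
\[
\Psi(A,w/T)-\Psi(A,0)\mathbf{1}_{m(w)\le T}\ll_N(1+|A|)^{-N}\min\left(e^k,\,1,\,e^{O(\ell)-k}\right).
\]
Summing over $k$, we obtain
\[
\int\Psi(A,w/T)\dd\nu_A(w)=c_1(\cL-1)^n\Psi(A,0)+O_N\left((1+|A|)^{-N}\cL^{n-1}\ell^n\right).
\]
We insert this in \eqref{eq:disintegration} and apply Lemma \ref{lem:integrable}.
\end{proof}

\part{Local computations}

\section{The central elements}

\begin{prop}\label{prop:centre}
Fix $0<\tau\le\tau_0$, $\phi\in C^\infty_4$ and an integer $N\ge0$. For every irreducible unitary $\pi$ and every $X\ge1$ we have
\[
\pi_{X,\tau}(\phi)=\left(\frac X{C(\pi)}\right)^{N/d}\pi_{X,\tau}(\psi),
\]
where $\psi$ lies in a bounded subset of $C^\infty_4$ independent of $\pi$ and $X$.
\end{prop}

\begin{proof}
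We use Duflo's description \cite{Du2} of the Harish-Chandra isomorphism. Let $p$ be an invariant element of the symmetric algebra of $\g\otimes_\R\C$, viewed as a polynomial on the dual space. Apply to $p$ the constant coefficient differential operator given by the Taylor series of $j^{1/2}$, and then symmetrize. The result is central in the enveloping algebra. It acts on $\pi$ by the value of $p$ at the infinitesimal character.

The algebra $\g\otimes_\R\C$ has one simple factor for each $\iota$. We take for $p$ the polynomials $1,p_1,\dots,p_n$ on each factor. By \eqref{eq:charpoly} they have degree at most two in $W$, and differentiation preserves this property. So we obtain finitely many central elements, each of which is a linear combination of monomials with at most two factors from $W$.

Up to signs, their eigenvalues on $\pi$ are the coefficients of the polynomials $\prod_j(z-(\lambda_j^\iota)^2)$. By \eqref{eq:mahler}, one of these elements, say $\mathsf{z}$, has an eigenvalue $\alpha$ with $|\alpha|\gg C(\pi)^{1/d}$.

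For $Z\in W$ we have $Z=T\cdot D_TZ$, and for $Z\in\h$ we have $Z=D_TZ$. So Lemma \ref{lem:calculus}(3) gives
\[
\alpha^N\pi_{X,\tau}(\phi)=\pi(\mathsf{z})^N\pi_{X,\tau}(\phi)=T^{2N}\pi_{X,\tau}(\psi'),
\]
with $\psi'$ in a bounded subset of $C^\infty_4$. As $T^2=X^{1/d}$, the claim follows.
\end{proof}

\section{The characters}

\subsection{Tempered representations}

\begin{lem}\label{lem:generic-orbit}
Let $\pi$ be irreducible and tempered, with $\cO_\pi\subset\cO_P$ as in \eqref{eq:kirillov}. If $\pi$ is generic then $\cO_\pi\supset\cO_P\cap\cS$. Otherwise $\cO_\pi\cap\cS=\emptyset$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:one-orbit}, the set $\cO_P\cap\cS$ is a single orbit. So one of the two alternatives holds, and we have to decide which.

Let $\mu_s$ be the symplectic measure on $s\cO_\pi$, for $s>0$. On $s^{-1}\Omega$ its Fourier transform is $s^{r_0}\theta_\pi(sY)$. The measures $\mu_s$ are uniformly tempered, by Proposition \ref{prop:volume}(1) with $T=1$. So (G1) and (G3) show that they converge weakly as $s\to0$. The limit is a non-zero measure on the regular nilpotent set if $\pi$ is generic, and is zero otherwise.

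Now fix a regular nilpotent element. By Proposition \ref{prop:distinguished}(1) it has a neighbourhood contained in the cone $\cS$. Under the second alternative, every $\mu_s$ vanishes on this neighbourhood. Under the first, $\mu_s$ is there the measure \eqref{eq:leray} on a full fibre of the submersion $\xi\mapsto P_\xi$. It then converges to the non-zero measure on the nilpotent fibre. Hence the first alternative holds exactly when $\pi$ is generic.
\end{proof}

\subsection{Generic unitary representations}

\begin{prop}\label{prop:character}
Let $\pi$ be an irreducible unitary representation that is generic or tempered. There are a monic $P$ with $\|P\|^d\asymp C(\pi)$ and a positive measure $\mathsf{m}$ on $\g\times\g$ such that
\[
\theta_\pi(\psi)=\int\hat\psi(\xi-i\eta)\dd\mathsf{m}(\xi,\eta),\qquad\psi\in C_c^\infty(\Omega).
\]
We have $|\eta|\ll1$ on the support of $\mathsf{m}$. The first marginal $\mu$ of $\mathsf{m}$ is at most a constant multiple of $\omega_P$. If $\pi$ is generic then $\mu\ge\omega_P$ on $\cS$.
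\end{prop}

\begin{proof}
For tempered $\pi$ we take $\eta=0$ and use \eqref{eq:kirillov} and Lemma \ref{lem:generic-orbit}.

Otherwise write $\pi=\Ind_{MU}^G(\sigma\otimes e^\nu)$ as in (G1). We view $\nu$ as a central element of the Lie algebra $\mathfrak{m}$ of $M$. By (G2), $|\nu|\ll1$. Let $K$ be a maximal compact subgroup of $G$, let $\mathfrak{u}$ be the Lie algebra of $U$, and put
\[
\psi^{M}(Z):=\int_K\int_{\mathfrak{u}}\psi\big(\Ad(k)(Z+Y)\big)\dd Y\dd k,\qquad Z\in\mathfrak{m}.
\]
The Weyl discriminant of the group at $\exp Y$ is $j(Y)$ times that of the Lie algebra at $Y$, in absolute value. So the formula for induced characters \cite[Ch.~X]{Kn} takes the form
\[
\theta_\pi(\psi)=\theta_\sigma\big(e^{\langle\nu,\cdot\rangle}\psi^M\big)
\]
for suitable Haar measures; compare \cite{Du1,Ro1}. By Fourier inversion, the map $\psi\mapsto\psi^M$ commutes with the Fourier transform. As $\psi$ has compact support, this identity persists at complex arguments. Kirillov's formula for $\sigma$ therefore gives
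\[
\theta_\pi(\psi)=\int_K\int_{\cO_\sigma}\int_{\mathfrak{u}}\hat\psi\big(\Ad(k)(\zeta+Y)-i\Ad(k)\nu\big)\dd Y\dd\zeta\dd k.
\]
We let $\mathsf{m}$ be the image of the measure on the right under the map
\[
(k,\zeta,Y)\mapsto\big(\Ad(k)(\zeta+Y),\ \Ad(k)\nu\big).
\]

The marginal $\mu$ does not depend on $\nu$. It is a tempered $G$-invariant measure supported on one fibre of $\xi\mapsto P_\xi$. Setting $\nu=0$, we see that its Fourier transform agrees on $\Omega$ with $\theta_{\pi_0}$, where $\pi_0:=\Ind_{MU}^G\sigma$. The representation $\pi_0$ is a sum of boundedly many irreducible tempered representations, all with the same polynomial $P$. By the uniqueness argument of \S\ref{sec:kirillov}, $\mu$ is the sum of the measures attached to them by \eqref{eq:kirillov}. This gives the upper bound for $\mu$.

The representations $\pi_0$ and $\pi$ have the same $K$-types, hence the same Gelfand--Kirillov dimension. So some constituent of $\pi_0$ is generic, by (G1). Lemma \ref{lem:generic-orbit} then gives the lower bound for $\mu$. Finally, the infinitesimal characters of $\pi$ and $\pi_0$ differ by $O(1)$. Thus $\|P\|^d\asymp C(\pi)$.
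\end{proof}

\part{Endgame}

\section{Assembling everything}

Let $\pi$ be an irreducible unitary representation that is generic or tempered, and let $P$ and $\mu$ be as in Proposition \ref{prop:character}. Since $T^{2d}=X$ and $\|P\|^d\asymp C(\pi)$, we have
\begin{equation}\label{eq:logs}
\cL-1=\frac1d\log^+\frac X{C(\pi)}+O(1),\qquad\cL\asymp L.
\end{equation}
Put $\cV(R):=\mu(\cB(R))$. Proposition \ref{prop:volume}(1) gives
\begin{equation}\label{eq:V-upper}
\cV(R)\ll R^BL^n\qquad(R\ge1).
\end{equation}
If $\pi$ is generic and $X\ge C(\pi)$, then Proposition \ref{prop:volume}(2) gives
\begin{equation}\label{eq:V-lower}
\cV(R_0)\gg L^n,
\end{equation}
with $R_0$ depending only on $n$.

\begin{lem}\label{lem:trace}
Let $\psi$ range over a bounded subset of $C^\infty_4$. Uniformly for $0<\tau\le\tau_0$ and $X\ge1$ we have
\[
\tr\pi_{X,\tau}(\psi)=\int\hat\psi(\tau D_T\xi)\dd\mu(\xi)+O\left(\tau\int\frac{\mathrm{d}\mu(\xi)}{(1+\tau|D_T\xi|)^{B+2}}\right).
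\]
In particular, $\tr\pi_{X,\tau}(\psi)\ll\tau^{-B}L^n$.
\end{lem}

\begin{proof}
After the change of variables $Y\mapsto\tau D_TY$, Proposition \ref{prop:character} gives
\[
\tr\pi_{X,\tau}(\psi)=\int\hat\psi(\tau D_T\xi-i\eta')\dd\mathsf{m}(\xi,\eta),\qquad\eta':=\tau D_T\eta=O(\tau).
\]
The function $\hat\psi(\cdot-i\eta')-\hat\psi$ is the Fourier transform of $(e^{\langle\eta',\cdot\rangle}-1)\psi$. Every derivative of the latter is $O(\tau)$. This gives the error term. The last claim follows from \eqref{eq:V-upper} by dyadic summation.
\end{proof}

\section{Proof of the theorems}

\subsection{Proof of Theorem \ref{thm:existence}}

Fix $\phi\in C^\infty_1$ with $\hat\phi\ge0$ everywhere and $\hat\phi\ge1$ on the unit ball. A multiple of the convolution square of a narrow even bump function will do.

We first choose a scale at which $\cV$ grows regularly. Let $R_1\ge\max(R_0,1/\tau_0)$ be a constant, to be fixed below. By \eqref{eq:V-upper}, the quantity $\cV(R)R^{-B-1}$ attains a maximum on the set $\{2^kR_1:k\in\Z_{\ge0}\}$. Let $R$ be a point where it does. By \eqref{eq:V-upper} and \eqref{eq:V-lower},
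\[
L^nR_1^{-B-1}\ll\cV(R)R^{-B-1}\ll L^nR^{-1},
\]
so $R\ll R_1^{B+1}$. Moreover $\cV(2^kR)\le2^{k(B+1)}\cV(R)$ for all $k\ge0$. Putting $t:=1/R$, we deduce that
\begin{equation}\label{eq:doubling}
\int\frac{\mathrm{d}\mu(\xi)}{(1+t|D_T\xi|)^{B+2}}\ll\cV(R),
\end{equation}
with an implied constant independent of $R_1$.

Let $S:=\pi_{X,t}(\phi)$. By Lemma \ref{lem:calculus}(2), $S^3=\pi_{X,t}(\phi*\phi*\phi+t\psi)$ with $\psi$ in a bounded set. So Lemma \ref{lem:trace} and \eqref{eq:doubling} give
\[
\tr S^3=\int\hat\phi(tD_T\xi)^3\dd\mu(\xi)+O\big(t\,\cV(R)\big),
\]
again with an implied constant independent of $R_1$. The integral is at least $\cV(R)$, and $t\le1/R_1$. We now fix $R_1$, in terms of $n$ only, so that the error is at most $\cV(R)/2$. Then $t\asymp1$ and
\[
|\tr S^3|\ge\tfrac12\cV(R)\gg L^n.
\]

Let $s_1\ge s_2\ge\cdots$ be the singular values of $S$. Lemma \ref{lem:calculus} and Lemma \ref{lem:trace} bound $\|S\|$ and $\tr S^*S$. Together with H\"older's inequality for Schatten norms, this gives
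\[
s_1\ll1,\qquad\sum_is_i^2\ll L^n,\qquad\sum_is_i^3\ge|\tr S^3|\gg L^n.
\]
The terms with $s_i<c$ contribute at most $c\sum_is_i^2$ to the last sum. For a small constant $c>0$ this is at most half of that sum. Hence the number of $i$ with $s_i\ge c$ is positive and $\gg L^n$.

Let $\cE$ be the span of the eigenvectors of $SS^*$ with eigenvalue at least $c^2$. It is non-zero, and $\dim\cE\gg L^n$. Every $v\in\cE$ can be written as $v=Sv'$ with $\|v'\|\le\|v\|/c$. In particular, $v$ is smooth. As $t\asymp1$, parts (1) and (3) of Lemma \ref{lem:calculus} give
\[
\|\pi(D_TZ_1)\cdots\pi(D_TZ_k)v\|\ll_k\|v\|\qquad\text{whenever }|Z_1|,\dots,|Z_k|\le1.
\]
This is the third property. Finally, write $g\in K(X,\tau)$ as $\exp(\tau D_TY)$ with $|Y|<1$. By unitarity,
\[
\|\pi(g)v-v\|\le\tau\|\pi(D_TY)v\|\ll\tau\|v\|.
\]
This is the second property.\qed

\subsection{Proof of Theorem \ref{thm:upper}}

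We may assume that $\tau\le\tau_0$. Fix a non-zero $\phi\in C^\infty_{1/2}$ with $\phi\ge0$, and put $S:=\pi_{X,\tau}(\phi)$. This operator is the integral of $\pi$ against a positive measure on $K(X,\tau)$ of total mass $a\asymp1$. If $\|\pi(g)v-v\|\le\delta\|v\|$ for all $g\in K(X,\tau)$, then
\begin{equation}\label{eq:S-lower}
\|Sv\|\ge a(1-\delta)\|v\|.
\end{equation}
Proposition \ref{prop:centre} gives $\|S\|\ll_\tau(X/C(\pi))^{1/d}$, which proves (1). For (2), we sum the square of \eqref{eq:S-lower} over an orthonormal set of such vectors. By Lemmas \ref{lem:calculus} and \ref{lem:trace},
\[
a^2(1-\delta)^2\,\cN(\pi;X,\tau,\delta)\le\tr S^*S\ll_\tau L^n.
\]
This proves (2).\qed

\subsection{Proof of Theorem \ref{thm:trace}}

Part (1) follows from Lemma \ref{lem:trace} and Proposition \ref{prop:centre}. For tempered $\pi$, formula \eqref{eq:kirillov} gives
\[
\tr\pi_{X,\tau}(\phi)=\int_{\cO_\pi}\Psi(D_T\xi)\dd\omega_P(\xi),\qquad\Psi(\xi):=\hat\phi(\tau\xi).
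\]
If $\pi$ is generic, then $\cO_\pi$ contains $\cO_P\cap\cS$ by Lemma \ref{lem:generic-orbit}. Proposition \ref{prop:main-term} and \eqref{eq:logs} then give (2), with $\kappa=c_0c_1d^{-n}$. If $\pi$ is not generic, then $\cO_\pi$ does not meet $\cS$. The roots of $P$ have moduli $|\lambda_j^\iota|^2$, so the second estimate of Proposition \ref{prop:main-term} gives (3).\qed

\subsection{Proof of Corollary \ref{cor:weyl}}

Take $\phi$ as in the proof of Theorem \ref{thm:upper}, and write $\pi_{X,\tau}(\phi)=\pi(f)$ with $f\in C_c^\infty(G)$. Then $f$ is supported in $K(X,\tau)\subset K(1,\tau)$. As $D_T$ has real determinant $T^{-2nd}=X^{-n}$, we have $\|f\|_{L^2}^2\ll_\tau X^n$.

We fix $\tau$ so small that two conditions hold. First, no non-trivial element of $\Gamma$ is conjugate into $K(1,\tau)K(1,\tau)^{-1}$. This is possible because $\Gamma$ is torsion-free and cocompact. Second, the spaces $\cE$ of Theorem \ref{thm:existence} satisfy $\|\pi(g)v-v\|\le\|v\|/2$ for $g\in K(X,\tau)$.

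By the first condition, only the identity contributes to the geometric side of the trace formula for $f*f^*$. Hence
\[
\sum_\pi m_\Gamma(\pi)\tr\big(\pi(f)\pi(f)^*\big)=\mathrm{vol}(\Gamma\backslash G)\,\|f\|_{L^2}^2\ll_\Gamma X^n.
\]
Every term on the left is non-negative. By the second condition and \eqref{eq:S-lower}, the trace is $\gg L(\pi,X)^n$ for each generic $\pi$ with $C(\pi)\le X$.\qed

\end{document}
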